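# Unitary R-matrices: partial traces, indices, characters and localization

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine exactly which matrices are partial traces of unitary R-matrices, and we compute the Jones index and the minimal index of every Yang–Baxter endomorphism. We show that the Yang–Baxter characters of the infinite braid group are exactly those built from weakly integral unitary braided fusion categories, phases and rational weights. We also prove the open direction of the unitary Rowell–Wang localization conjecture. The main tool is a theorem reducing every finitely generated unitary braided category to a fusion category.

## 1. Introduction

An *R-matrix* is a unitary $R$ on $V\otimes V$, with $d=\dim V<\infty$, such that $R_1R_2R_1=R_2R_1R_2$. Here $R_k$ acts on the tensor factors $k,k+1$. Any such solution $y$ in a tensor category defines representations $\rho_y$ of the braid groups $B_n$.

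Let $\mathcal F_n=\operatorname{End}(V^{\otimes n})$. Let $\mathcal N$ be the II$_1$ factor generated by these algebras, with trace $\tau$ and shift $\varphi$. Let $\mathcal M\supset\mathcal N$ be the type III$_{1/d}$ factor generated by the Cuntz algebra $\mathcal O_d$. Statements about $\mathcal M$ and $\mathcal N$ assume $d\ge2$. The *Yang–Baxter endomorphism* $\lambda_R$ of $\mathcal M$ satisfies
$$\lambda_R(x)=u_nxu_n^*\quad(x\in\mathcal F_n),\qquad u_n=R_1\cdots R_n .$$
Put
$$\mathcal L=\{R_1,R_2,\dots\}'',\qquad \tau_R=\tau\circ\rho_R,\qquad A=A_R=(\operatorname{Tr}\otimes\operatorname{id})(R).$$
We call $\tau_R$ the *character* and $A$ the *partial trace* of $R$.

### Previous results

Conti and Lechner [CL] proved that $A$ is normal, that it equals the right partial trace, and that its unitary equivalence class is determined by $d$ and $\tau_R$. Building on [CP], they bounded the minimal index $\operatorname{Ind}\lambda_R$ and the Jones index:
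$$\max\{|\operatorname{spec}R|,|\operatorname{spec}A|^2\}\le\operatorname{Ind}\lambda_R\le[\mathcal N:\lambda_R(\mathcal N)]\le\min\{d^2,d^4\|A^{-1}\|^4\}.$$
They deduced that $\|R-\mu\|\ge1-2^{-1/4}\approx0.159$ for non-scalar $R$ and $|\mu|=1$. They asked whether $A$ is always invertible and whether the Jones index is always an integer, and they posed the problem of classifying the characters $\tau_R$.

The characters are known for involutive $R$ [LPW], for $d=2$, and for $R$ with two eigenvalues [Le, GR26]. The general problem is recorded as open in [Le].

An object $X$ of a braided category has a *unitary localization* if there is an R-matrix $R$ such that $\rho_R$ and $\rho_X:=\rho_{c_{X,X}}$ have the same kernel in $\mathbb CB_n$ for all $n$. Rowell and Wang conjectured that a simple object of a unitary braided fusion category has a unitary localization if and only if $d_X^2\in\mathbb Z$, where $d_X$ is its dimension ([RW]; see [GR26, Conjecture 1.2]). They proved "only if" when the braid group generates every $\operatorname{End}(X^{\otimes n})$. Galindo [Ga] recently proved "if" and records "only if" as open.

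### New results

**Theorem A.** A matrix is the partial trace of an R-matrix if and only if it is normal and, for each eigenvalue $z$ of multiplicity $m$, the number $|z|^2$ is a positive integer dividing $m^2$. In particular, $A_R$ is always invertible.

The spectrum of a non-scalar R-matrix lies in no arc of length less than $\pi/2$. Thus $\|R-\mu\|\ge2\sin(\pi/8)\approx0.765$ for $|\mu|=1$, and this is sharp.

**Theorem B.** For every R-matrix,
$$[\mathcal L:\varphi(\mathcal L)]=[\mathcal N:\lambda_R(\mathcal N)]=d\operatorname{Tr}(|A|^{-2}),$$
$$\operatorname{Ind}\lambda_R=\big(\operatorname{Tr}|A|^{-1}\big)^2=\lim_n\big(\dim\rho_R(\mathbb CB_n)\big)^{1/n}.$$
If $|A|$ is scalar, in particular if $\lambda_R$ is irreducible, these numbers all equal one integer dividing $d^2$. Moreover, $\lambda_R$ is ergodic if and only if $A$ is unitary, if and only if the Jones index is $d^2$.

So the Jones index is always rational, and every positive integer occurs. It need not be an integer: $A=\operatorname{diag}(2,2,1)$ gives $9/2$.

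For the next theorem, a *datum* consists of:

- a unitary braided fusion category $\mathcal B$ that is weakly integral, meaning $d_Z^2\in\mathbb Z$ for all simple $Z$;
- simple objects $X_1,\dots,X_s$ of $\mathcal B$, with repetitions allowed;
- complex numbers $q_{ij}$ of modulus one;
- positive rational numbers $t_i$ with sum $1$.

On the object $\bigoplus_iX_i$ define $y=\bigoplus_{i,j}q_{ij}\,c_{X_i,X_j}$ and $H=\bigoplus_i(t_i/d_{X_i})1_{X_i}$. The *character of the datum* is
$$\chi(\beta)=\operatorname{tr}\big(H^{\otimes n}\rho_y(\beta)\big),\qquad\beta\in B_n .$$

**Theorem C.** The characters of R-matrices are exactly the characters of data.

The involutive characters of [LPW] are the case $\mathcal B=\mathrm{Hilb}$, $q_{ii}=\pm1$, and $q_{ij}=1$ for $i\ne j$. The $t_i$ are then the Thoma parameters.

**Theorem D.** If a simple object $X$ of a unitary braided category has a unitary localization, then $d_X^2\in\mathbb Z$. Together with [Ga], this proves the unitary Rowell–Wang localization conjecture.

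These results rest on a structure theorem for categories with infinitely many simple objects. A functor is *dominant* if every object of its target is a summand of an object in its image.

**Theorem E.** Let $\mathcal C$ be a finitely generated unitary braided category. There are dominant unitary tensor functors
$$\mathcal C\xrightarrow{F}\mathcal D\xrightarrow{G}\mathcal B$$
between unitary braided categories such that $F$ is braided and $\mathcal B$ is a fusion category. Moreover, $\mathcal D$ is graded by an abelian group with a unitary bicharacter $\gamma$, and for simple $Y,Z\in\mathcal D$,
$$G(c_{Y,Z})=\gamma(\deg Y,\deg Z)\,c_{GY,GZ}.$$
In particular, every dimension in a unitary braided category is a cyclotomic integer.

Different data can have the same character, so Theorem C does not give a unique normal form. We do not treat non-unitary localizations.

## 2. Growth of braid algebras

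A *unitary braided category* (UBC) is a C\*-tensor category with simple unit, conjugates, finite direct sums, subobjects and a unitary braiding $c$. We take categories to be strict and write $XY$ and $X^n$ for tensor products.

We use the following standard facts [LR, Mü]. A UBC is semisimple. Solutions $r:\mathbf 1\to\bar XX$, $\bar r:\mathbf 1\to X\bar X$ of the conjugate equations satisfy $\|r\|\|\bar r\|\ge d_X$. They are *standard* when $\|r\|^2=\|\bar r\|^2=d_X$. Standard solutions define faithful positive traces $\operatorname{tr}$, partial traces, and a ribbon structure with unitary twist $\theta_X=(\operatorname{tr}\otimes\operatorname{id})(c_{X,X})$. By Frobenius reciprocity,
$$d_W\ge d_Y/d_X\quad\text{if $Y,W$ are simple and }W\subset YX. \tag{1}$$

Fix $X\ne0$ and put $\delta=d_X$. Let $\omega$ denote the normalized categorical trace. Let $D_n\subset\operatorname{End}(X^n)$, $n\geq0$, be unital \*-subalgebras with $\rho_X(B_n)\subset D_n$ and $D_{n-1}\otimes1\subset D_n$. Define
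$$g_n=\sum_\xi\xi\xi^*,$$
where $\xi$ runs over an orthonormal basis of $L^2(D_n,\omega)$.

On a block $M_k(\mathbb C)$ of $D_n$ whose minimal projections have trace $t$, the element $g_n$ is the scalar $k/t$. Since $t\ge\delta^{-n}$ and $kt\le1$, we have $0<g_n\le\delta^{2n}$. Also, $\omega(g_na)$ is the trace of left multiplication by $a$ on $D_n$. In particular $\omega(g_n)=\dim D_n$.

**Lemma 2.1.** $\ \omega(g_{n-1}g_n^{-1})\le\delta^{-2}\big(1+(\delta^2-1)/n\big)$.

*Proof.* Work in $\operatorname{End}(X^n\bar X)$. Let $e=e_n=1\otimes\delta^{-1}\bar r\bar r^*$ be the Jones projection. For $k<n$ put $e_k=c_ke_{k+1}c_k^*$, where $c_k$ is the braiding in positions $k,k+1$.

Thus $\delta e_k$ consists of a cap and a cup joining positions $k$ and $n+1$, both passing on the same side of the intermediate strands. If we close the first $k$ strands to the left, the cap and cup join into one strand that can be pulled straight. So the normalized partial trace of $e_k$ over these strands is $\delta^{-2}1$. For $l>k$, the projection $e_l$ acts trivially on these strands. Hence
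$$\omega(e_k)=\delta^{-2},\qquad\omega(e_ke_l)=\delta^{-4}\quad(k\ne l).$$

The orthogonal projection onto the commutant of $D_n$ is $Q(x)=\sum_\xi g_n^{-1}\xi x\xi^*$. The $e_k$ are conjugate under unitaries of $D_n$, so $Q(e_k)=Q(e)$. Therefore
$$\|Q(e)\|_2^2\le\Big\|\frac1n\sum_ke_k\Big\|_2^2=\delta^{-4}\Big(1+\frac{\delta^2-1}n\Big).$$

Let $\mathbb E$ be the $\omega$-preserving expectation of $\operatorname{End}(X^n)$ onto $\operatorname{End}(X^{n-1})$. For $a\in\operatorname{End}(X^n)$ we have $eae=\mathbb E(a)e$ and $\omega(ae)=\delta^{-2}\omega(a)$. Let $\xi'$ run over an orthonormal basis of $D_{n-1}$. Then
$$\delta^2\|Q(e)\|_2^2=\delta^2\omega(eQ(e))=\sum_\xi\|\mathbb E(g_n^{-1/2}\xi)\|_2^2\ge\sum_{\xi,\xi'}|\langle g_n^{-1/2}\xi,\xi'\rangle|^2=\omega(g_n^{-1}g_{n-1}).$$
The two estimates give the claim. ∎

Put $P(n)=\prod_{k=1}^n(1+(\delta^2-1)/k)$, which grows at most polynomially. Part (a) below sharpens the amenability theorem of Longo and Roberts [LR].

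**Corollary 2.2.**

(a) $\delta^{2n}/P(n)\le\dim\rho_X(\mathbb CB_n)\le\dim\operatorname{End}(X^n)\le\delta^{2n}$.

(b) $X^n$ has a simple summand $W$ with $d_W^2\le P(n)$.

(c) For large $n$, there is a simple $W\subset X^n$ such that every simple summand of $W\bar X$ occurs in $X^{n-1}$.

(d) A unitary tensor functor from a UBC to a rigid C\*-tensor category with simple unit preserves dimensions, standard solutions and traces.

*Proof.* (a) Take $D_n=\rho_X(\mathbb CB_n)$. The elements $g_{k-1}$ and $g_k$ commute. By Jensen's inequality and Lemma 2.1,
$$\log\omega(g_n)\ge\omega(\log g_n)\ge-\sum_{k=1}^n\log\omega(g_{k-1}g_k^{-1})\ge\log\big(\delta^{2n}/P(n)\big).$$
The upper bound follows from $g_n\le\delta^{2n}$ for $D_n=\operatorname{End}(X^n)$.

(b) The multiplicities $N_W=[X^n:W]$ satisfy $\sum N_W^2\le(\sum N_W)^2\le\delta^{2n}/\min d_W^2$. Now use (a).

(c) Take $D_n=\operatorname{End}(X^n)$, with minimal central projections $z_W$. Then $g_nz_W=([X^n:W]\delta^n/d_W)z_W$. For simple $W'\subset X^{n-1}$ we have $\omega(z_{W'}z_W)=[X^{n-1}:W'][W\bar X:W']d_W\delta^{-n}$. Hence
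$$\omega(g_ng_{n-1}^{-1})=\sum_W\omega(z_W)\frac{\delta}{d_W}\sum_{W'\subset X^{n-1}}[W\bar X:W']\,d_{W'}.$$
If (c) fails for $n$, then by (1) each inner sum is at most $d_W\delta-d_W/\delta$. So the total is at most $\delta^2-1$. By Cauchy–Schwarz and Lemma 2.1 it is at least $\delta^2/(1+(\delta^2-1)/n)$. This is impossible for large $n$.

(d) The image of a standard solution gives $d_{FX}\le\delta$. Since $F$ is faithful, $d_{FX}^{2n}\ge\dim\operatorname{End}(X^n)$, so $d_{FX}\ge\delta$ by (a). The image solution is therefore standard. ∎

## 3. Proof of Theorem E

Write $M_{Y,Z}=c_{Z,Y}c_{Y,Z}$, so that $\theta_{YZ}=(\theta_Y\otimes\theta_Z)M_{Y,Z}$. For simple $Y$ define the scalar $s_Y(Z)$ by
$$(\operatorname{id}\otimes\operatorname{tr})(M_{Y,Z})=s_Y(Z)1_Y.$$
It is additive and multiplicative in $Z$, and $s_{\bar Y}(Z)=s_Y(\bar Z)=\overline{s_Y(Z)}$. By unitarity $|s_Y(Z)|\le d_Z$. For $|\zeta|=1$ we have $s_Y(Z)=\zeta d_Z$ exactly when $M_{Y,Z}=\zeta1$.

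An object $Y$ is *transparent* if $M_{Y,Z}=1$ for all $Z$. A *boson* is a transparent simple object with twist $1$. A UBC is *reduced* if $\mathbf 1$ is its only boson.

We use Müger's crossed product [Mü, §§3–4], which rests on Doplicher–Roberts duality and needs no finiteness assumption:

> For every UBC $\mathcal C$ there are a UBC $\mathcal D$ and a dominant unitary braided functor $F:\mathcal C\to\mathcal D$ that sends each boson to a multiple of $\mathbf 1$.

This $\mathcal D$ is reduced. Indeed, let $Z\subset FW$ be a boson, with $W$ simple. By Corollary 2.2(d), $\theta_W=\theta_Z=1$ and $s_W(T)=s_Z(FT)=d_T$ for all $T$. So $W$ is a boson, and $Z\cong\mathbf 1$.

**Proposition 3.1.** Let $\mathcal D$ be a finitely generated reduced UBC. The group $\Gamma$ of classes of invertible objects has finitely many orbits on the classes of simple objects.

*Proof.* Choose a generator $X\cong\bar X$ containing $\mathbf 1$, and put $\delta=d_X$. The numbers $s_Y(X)$ are real and at least $2-\delta$.

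*Step 1: there is $\epsilon\in(0,1)$ such that $|s_Y(X)|\le\delta-\epsilon$ for all non-invertible simple $Y$.*

Put $\ell(Y)=\|M_{Y,X}-1\|$. This vanishes exactly when $Y$ is transparent. By naturality it does not increase on passing to subobjects. By the hexagon identities, $\ell(YY')\le\ell(Y)+\ell(Y')$.

For simple $Y$ we have $\operatorname{tr}|M_{Y,X}-1|^2=2d_Y(\delta-s_Y(X))$. By (1), every nonzero projection in $\operatorname{End}(YX)$ has trace at least $d_Y/\delta$. Therefore
$$\ell(Y)^2\le2\delta\,(\delta-s_Y(X)),$$
and the same bound holds for $\ell(\bar Y)^2$.

Choose $\epsilon$ so that $2\sqrt{2\delta\epsilon}<\ell(Z)$ for each of the finitely many non-transparent simple $Z\subset X^2$. Suppose $s_Y(X)>\delta-\epsilon$. Then $\ell(\bar YY)\le2\sqrt{2\delta\epsilon}$, so every common simple summand of $\bar YY$ and $X^2$ is transparent.

Any transparent simple $Z\subset\bar YY$ is trivial. Indeed, $Y\subset YZ$ gives $\theta_Y=\theta_Y\theta_Z$, so $Z$ is a boson. Thus for each simple $X'\subset X$,
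$$\dim\operatorname{End}(YX')=\dim\operatorname{Hom}(\bar YY,X'\bar X')=1.$$
So $M_{Y,X'}$ is a scalar $\zeta$, and then $M_{\bar Y,X'}=\bar\zeta$. It follows that $\bar YY$ is transparent. All its simple summands are therefore trivial, and $Y$ is invertible.

*Step 2: invertible objects have positive density.*

Let $\mu_n(Y)=[X^n:Y]d_Y/\delta^n$, a probability measure on the simple objects. For even $n$, compute $\delta^{-n}\operatorname{tr}M_{X^n,X^{2j}}$ in two ways:
$$\sum_Y\mu_n(Y)s_Y(X)^{2j}=\sum_Z[X^{2j}:Z]\,d_Z\Big(\frac{s_Z(X)}\delta\Big)^n\ge[X^{2j}:\mathbf 1]\ge\frac{\delta^{2j}}{P(j)}.$$
The last inequality is Corollary 2.2(a). By Step 1,
$$\mu_n(\Gamma)\ge P(j)^{-1}-(1-\epsilon/\delta)^{2j}.$$
For a fixed large $j$, the right side is positive and independent of $n$.

*Step 3: recurrence.*

The Markov chain $p(Y,W)=[YX:W]d_W/(\delta d_Y)$, started at $\mathbf 1$, has law $\mu_n$ at time $n$. It is $\Gamma$-equivariant, so it descends to an irreducible chain $\bar p$ on the orbits.

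Each element of the stabilizer $\Gamma_Y$ occurs in $Y\bar Y$. Hence $\pi([Y]):=d_Y^2/|\Gamma_Y|\ge1$. The measure $\pi$ is reversible, because
$$\pi([Y])\,\bar p([Y],[W])=\frac{d_Yd_W}{\delta|\Gamma_Y||\Gamma_W|}\sum_{g\in\Gamma}[YX:gW]$$
is symmetric in $Y$ and $W$.

By Step 2 the return probabilities to $[\mathbf 1]$ do not tend to zero. So the chain is positive recurrent, and its invariant measure $\pi$ is finite. Since $\pi\ge1$, there are finitely many orbits. ∎

*Proof of Theorem E.* Take Müger's functor $F:\mathcal C\to\mathcal D$. Let $U$ be the universal grading group of $\mathcal D$. It is finitely generated and abelian, and each of its elements is the degree of a simple object. By Proposition 3.1, $\deg\Gamma$ has finite index in $U$.

Each $g\in\Gamma$ defines a character $m_g$ of $U$ by $M_{g,Y}=m_g(\deg Y)1$. The map $g\mapsto m_g$ is a homomorphism, and $m_g(\deg g')=m_{g'}(\deg g)$. So if $\deg g=0$, then $m_g$ is a character of the finite group $U/\deg\Gamma$. If $m_g=1$, then $g$ is transparent. On transparent invertible objects the twist is a homomorphism to $\{\pm1\}$, and it is injective because $\mathcal D$ is reduced. Hence $\deg|_\Gamma$ has finite kernel.

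Choose $g_1,\dots,g_k\in\Gamma$ whose degrees form a basis of $U\otimes\mathbb R$. They generate a subgroup $\Lambda$ of finite index in $\Gamma$, and $N=[U:\deg\Lambda]$ is finite. By exponentiating a real bilinear form on $U\otimes\mathbb R$, choose a unitary bicharacter $\gamma$ of $U$ with
$$\gamma(\deg g_a,\deg g_b)=\begin{cases}\theta_{g_a}&a=b,\\ M_{g_a,g_b}&a<b,\\ 1&a>b.\end{cases}$$

Then $c'_{Y,Z}=\gamma(\deg Y,\deg Z)^{-1}c_{Y,Z}$ is another unitary braiding on $\mathcal D$. For $c'$, the elements of $\Lambda$ have twist $1$ and trivial mutual monodromy. Consequently $g^N$ is a boson for $c'$ whenever $g\in\Lambda$.

Let $G:(\mathcal D,c')\to\mathcal B$ be Müger's functor. It sends the finite-index subgroup $\{g^N:g\in\Lambda\}$ of $\Gamma$ to $\mathbf 1$. By Proposition 3.1 and dominance, $\mathcal B$ has finitely many simple objects.

Finally, $GF$ preserves dimensions, and dimensions in a unitary fusion category are cyclotomic integers [ENO, Corollary 8.54]. For an object of an arbitrary UBC, apply this to the subcategory it generates. ∎

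**Corollary 3.2.** In a UBC, summands of an object of integer dimension have integer dimension.

*Proof.* By Theorem E we may work in a fusion category. There $d_Z$ is the Perron–Frobenius eigenvalue of a nonnegative integer matrix, so its Galois conjugates have modulus at most $d_Z$. If $d_Z+d_{Z'}\in\mathbb Z$, every Galois automorphism must therefore fix both terms. ∎

## 4. The category of an R-matrix

Write $\lambda=\lambda_R$. Let $E=\lambda\Phi$ be the expectation of $\mathcal M$ onto $\lambda(\mathcal M)$ that preserves the canonical KMS state, where $\Phi$ is the corresponding left inverse of $\lambda$. On $\mathcal N$ it is the trace-preserving expectation onto $\lambda(\mathcal N)$. Let $E_n:\mathcal N\to\mathcal F_n$ be the trace-preserving expectation. We use three facts from [CL, §2, Propositions 3.1 and 3.5, Theorem 3.8].

- **(F1)** $\mathcal L$ is a factor, $\lambda_R=\lambda_{R^*}=\varphi$ on $\mathcal L$, and $[\mathcal L:\varphi(\mathcal L)]\le[\mathcal N:\lambda(\mathcal N)]=\operatorname{Ind}E\le d^2$.
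- **(F2)** $\mathcal L_n:=\mathcal L\cap\mathcal F_n$ equals $\varphi^n(\mathcal L)'\cap\mathcal L$. It is also the fixed point algebra in $\mathcal L$ of $\lim_k\operatorname{Ad}(R_{n+1}\cdots R_k)$. Moreover, $\mathcal L_1\subset\lambda(\mathcal M)'\cap\mathcal M\subset\mathcal F_1$.
- **(F3)** $\Phi$ preserves $\mathcal L$ and acts on it as the normalized partial trace over the first tensor factor.

**Lemma 4.1.** $\ \Phi(R^*\varphi(x)R)=\varphi(\Phi(x))$ for all $x\in\mathcal L$.

*Proof.* By normality we may take $x\in\rho_R(\mathbb CB_n)$. Let $S$ be the R-matrix obtained by conjugating $R^*$ with the flip. Reverse the order of the factors of $V^{\otimes(n+1)}$. By (F3), the claim becomes
$$E_n(S_nx'S_n^*)=E_{n-1}(x')\qquad\text{for }x'\in\rho_S(\mathbb CB_n).$$

Let $\psi=\lim_k\operatorname{Ad}(S_n\cdots S_k)$. Then $\psi(x')=S_nx'S_n^*$, and $\psi(S_j)=S_{j+1}$ for $j\ge n$. So $\psi^k(x')=\operatorname{Ad}(S_{n+k-1}\cdots S_n)(x')$. Since $S_j$ commutes with $\mathcal F_n$ for $j>n$, we get $E_n\psi^k(x')=E_n\psi(x')$ for all $k\ge1$.

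By the mean ergodic theorem and (F2) for $S$, the averages of the $\psi^k(x')$ converge to an element of $\mathcal F_{n-1}$. Hence $E_n\psi(x')=E_{n-1}\psi(x')$. This equals $E_{n-1}(x')$, because $S_n$ commutes with $\mathcal F_{n-1}$. ∎

**Proposition 4.2.** There is a UBC $\mathcal C_R$, generated by an object $X$, such that $\operatorname{End}(X^n)=\mathcal L_n$ compatibly with tensor products and $c_{X,X}=R$. There is a positive invertible central element $h\in\mathcal L_1$ such that
$$\tau(f)=\operatorname{tr}(h^{\otimes n}f)\quad(f\in\mathcal L_n),\qquad A=d\,h\,\theta_X. \tag{2}$$
In particular, $|A|=dh$.

*Proof. Step 1: conjugates.* Tensor $\mathcal L$ with a type III factor to obtain a factor $\mathcal P$. Let $\sigma=\varphi\otimes\operatorname{id}$, and in this proof write $\Phi$ for $\Phi|_{\mathcal L}\otimes\operatorname{id}$. The finite-index endomorphisms of $\mathcal P$ form a rigid C\*-tensor category [Lo, LR]. By (F1) and (F2), $X=\sigma$ is an object of it, and $\operatorname{End}(X^n)=\mathcal L_n$. Fix a conjugate $\bar X=\bar\sigma$ and a standard solution $(r,\bar r)$.

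Both $\tau$ and $\operatorname{tr}$ are faithful traces on $\mathcal L_1$. So $\tau=\operatorname{tr}(h\,\cdot)$ there, with $h$ positive, invertible and central. A faithful normal expectation onto a subfactor is determined by its restriction to the relative commutant [CD, Hi]. Hence
$$\Phi(x)=r^*\bar\sigma(h^{1/2}xh^{1/2})\,r\qquad(x\in\mathcal P). \tag{3}$$
Iterating (3) gives the first formula in (2), because $\tau=\Phi^n$ on $\mathcal L_n$.

*Step 2: the rotated crossing is unitary.* Define
$$v=(r^*\otimes1\otimes1)(1\otimes R^*\otimes1)(1\otimes1\otimes\bar r)=r^*\bar\sigma(R^*\sigma(\bar r)):\ \bar XX\to X\bar X.$$
Put $x_0=h^{-1/2}\bar r\bar r^*h^{-1/2}$. By (3) and the conjugate equations,
$$\Phi(x_0)=1,\qquad\|x_0\|=\operatorname{tr}(h^{-1})=\tau(h^{-2}). \tag{4}$$
By (F1), $R^{\pm1}\sigma(a)=aR^{\pm1}$ for $a\in\mathcal L_1$. Lemma 4.1 extends to $\mathcal P$ by normality. Therefore
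$$vv^*=\Phi(R^*\sigma(x_0)R)=\sigma(\Phi(x_0))=1.$$
Since $\bar XX$ and $X\bar X$ have the same dimension, $v$ is unitary.

*Step 3: a half-braiding.* Give $X$ degree $1$ and $\bar X$ degree $-1$. Consider the category of words in $X,\bar X$. Keep all intertwiners between words of equal degree, and set the other morphism spaces to zero. Let $\mathcal A$ be its completion under sums and subobjects.

All morphisms between words are generated from the $\mathcal L_n$, $r$ and $\bar r$ by composition, tensor products and adjoints. Indeed, $v$ is so generated. Using $v^{\pm1}$, we may assume that the source is $X^a\bar X^b$ and the target is $\bar X^{b'}X^{a'}$, with $a-b=a'-b'$. Frobenius reciprocity identifies this morphism space with $\mathcal L_{a+b'}$.

Define unitaries $\varepsilon_W:WX\to XW$ for words $W$ by
$$\varepsilon_X=R,\qquad\varepsilon_{\bar X}=v,\qquad\varepsilon_{WW'}=(\varepsilon_W\otimes1)(1\otimes\varepsilon_{W'}).$$
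Naturality with respect to $f\in\mathcal L_n$ says $u_nfu_n^*=\varphi(f)$, which is (F1). Naturality with respect to $r^*$ and $\bar r$ follows from the identities
$$(1\otimes r^*)(v\otimes1)=(r^*\otimes1)(1\otimes R^*),\qquad(1\otimes v)(\bar r\otimes1)=(R^*\otimes1)(1\otimes\bar r),$$
which are consequences of the conjugate equations. Naturality passes to composites and tensor products, and by unitarity to adjoints. So $\varepsilon$ is a unitary half-braiding on $\mathcal A$.

*Step 4: the Drinfeld centre.* The objects of $\mathcal A$ equipped with unitary half-braidings form a UBC. Conjugates exist because the half-braiding of the dual object at $W$ is the transpose of the original half-braiding at $\bar W$, and transposition by standard solutions preserves unitarity. Let $\mathcal C_R$ be the full subcategory generated by $(X,\varepsilon)$. Then $c_{X,X}=R$.

Let $\eta$ be the half-braiding of $X^n$, and let $f\in\mathcal L_n$. We have $\eta_X=R_n\cdots R_1$, so the identity $\lambda_{R^*}(f)=\varphi(f)$ says that $f$ is compatible with $\eta_X$. It is then compatible with
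$$\eta_{\bar X}=(r^*\otimes1\otimes1)(1\otimes\eta_X^{-1}\otimes1)(1\otimes1\otimes\bar r),$$
and so with every $\eta_W$. Thus $\operatorname{End}_{\mathcal C_R}(X^n)=\mathcal L_n$.

By Corollary 2.2(d), the traces of $\mathcal C_R$ are those of Step 1. Finally, (3) and naturality of the braiding give $A/d=\Phi(R)=h\theta_X$. ∎

## 5. Proof of Theorem A

**Lemma 5.1.** Let $p\in\mathcal L_1$ be a minimal projection, of rank $m_p$ on $V$. Let $Y\subset X$ be the corresponding simple object, and write $|A|p=\kappa p$. Then $m_p=\kappa d_Y$, and both $d_Y^2$ and $\kappa^2$ are positive integers.

*Proof.* By (2), the projection onto a subobject $W\subset Y^n$ has rank $\kappa^nd_W$ on $V^{\otimes n}$. So $m_p=\kappa d_Y$, and
$$\kappa^nd_W\in\mathbb Z\qquad\text{for all }W\subset Y^n. \tag{5}$$

Apply Corollary 2.2(c) to $Y$. For the resulting $W$, both $\kappa^nd_W$ and $\kappa^{n-1}d_Wd_Y$ are positive integers. Hence $d_Y/\kappa$ is rational, and so are $d_Y^2$ and $\kappa^2$. By Theorem E, $d_Y^2\in\mathbb Z$.

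Now choose $W_n\subset Y^n$ as in Corollary 2.2(b). By (5), $d_{W_n}^2$ is rational, so it is an integer by Theorem E. Let $b$ be the denominator of $\kappa^2$. By (5) again, $b^n$ divides $d_{W_n}^2$, which grows at most polynomially. Hence $b=1$. ∎

*Necessity.* By (2), $A$ is a central element of $\mathcal L_1$. Decompose the eigenprojection of $z$ into minimal projections $p$, with corresponding simple objects $Y_p$. By Lemma 5.1, $|z|^2$ is a positive integer, and $m/|z|=\sum_pd_{Y_p}$ is an algebraic integer. So $m^2/|z|^2\in\mathbb Z$.

*Sufficiency.* In dimension $l$, the flip has partial trace $1$ and the identity has partial trace $l$. The Gaussian R-matrix has partial trace $\sqrt l$ ([GR14]; see [Le, §2]).

The operations $\boxtimes$ and $\boxplus$ of [CL, §4] satisfy $A_{R\boxtimes S}=A_R\otimes A_S$ and $A_{R\boxplus S}=A_R\oplus A_S$. If $|z|^2$ divides $m^2$, write $m=\prod_jl_j$ with the $l_j$ prime, and $|z|^2=\prod_jl_j^{e_j}$ with $e_j\in\{0,1,2\}$. A $\boxtimes$-product of the three basic examples, multiplied by a phase, then has partial trace $z1_m$. Take the $\boxplus$-sum over the eigenspaces.

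*The spectral gap.* Suppose the spectrum of $R$ lies in an arc of length less than $\pi/2$. After multiplying by a phase, $\operatorname{Re}R>1/\sqrt2$, so $\operatorname{Re}A>d/\sqrt2$. For each eigenvalue $z$, the positive integer $m^2/|z|^2$ is then less than $2$. So $m=|z|>d/2$. Thus there is only one eigenvalue, $|\operatorname{Tr}R|=d^2$, and $R$ is scalar.

The Gaussian R-matrix in dimension $2$ has spectrum $\{e^{\pm i\pi/4}\}$, which shows sharpness. ∎

## 6. Proof of Theorem B

The formulas are analogues of Longo's index–statistics theorem [Lo]. The upper bound refines the Doplicher–Haag–Roberts estimate for left inverses used in [CP].

*The Jones index.* The Pimsner–Popa inequality [PP], applied to (4), gives
$$\tau(h^{-2})\le[\mathcal L:\varphi(\mathcal L)]\le[\mathcal N:\lambda(\mathcal N)]. \tag{6}$$

By (F2), we can choose a partition of unity by minimal projections $q$ of $\lambda(\mathcal M)'\cap\mathcal M$ such that $hq=h_qq$ for scalars $h_q$. Put $I_q=[q\mathcal Nq:q\lambda(\mathcal N)]$. We claim that
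$$I_q\le(\tau(q)/h_q)^2. \tag{7}$$

The map $\Phi_q=\tau(q)^{-1}\Phi:q\mathcal Nq\to\mathcal N$ is unital and completely positive, and $q\lambda\Phi_q$ is the trace-preserving expectation onto $q\lambda(\mathcal N)$. Since $q$ commutes with $\lambda(\mathcal N)$, we have $\Phi(aq)=\Phi(qa)$ for $a\in\mathcal N$.

Let $x\in q\mathcal F_nq$ and put $a=xu_n^*q$. We have $xu_n^*=u_n^*\lambda(x)$ and $u_n^*=\lambda(u_{n-1}^*)R^*$. Hence
$$\Phi(a)=\Phi(xu_n^*)=u_{n-1}^*\Phi(R^*)x=h_q\,wx,$$
where $w=u_{n-1}^*\theta_X^*$ is unitary. Put $C=(h_q/\tau(q))^2$. The Kadison–Schwarz inequality gives
$$\Phi_q(xx^*)\ge\Phi_q(aa^*)\ge\Phi_q(a)\Phi_q(a)^*=C\,wxx^*w^*.$$
The function $b\mapsto\tau(b^k)$ is monotone on positive operators. So for all $k\geq1$ and all positive $b\in q\mathcal F_nq$,
$$\tau(\Phi_q(b)^k)\ge C^k\tau(b^k).$$
Approximating $b$ by $E_n(b)$ extends this to all positive $b\in q\mathcal Nq$.

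The downward basic construction [Jo, PP] provides a nonzero projection $b\in q\mathcal Nq$ with $\Phi_q(b)=I_q^{-1}$. Then $I_q^{-k}\ge C^k\tau(b)$ for all $k$, which proves (7).

By the local index formula [Jo],
$$[\mathcal N:\lambda(\mathcal N)]=\sum_q\frac{I_q}{\tau(q)}\le\sum_q\frac{\tau(q)}{h_q^2}=\tau(h^{-2}).$$
So (6) and (7) are equalities. Since $h=|A|/d$, the common value in (6) is $d\operatorname{Tr}(|A|^{-2})$.

*The minimal index.* Let $J_q$ be the index of the irreducible inclusion $q\lambda(\mathcal M)\subset q\mathcal Mq$. Restricting its Pimsner–Popa inequality to $q\mathcal Nq$ gives $J_q\ge I_q$. The expectation $E$ is tracial on the relative commutant, so Kosaki's local index formula [Ko] and (F1) give
$$\sum_qJ_q/\tau(q)=\operatorname{Ind}E=\sum_qI_q/\tau(q).$$
Hence $J_q=I_q$. The square root of the minimal index is additive [Hi, Lo], so
$$\sqrt{\operatorname{Ind}\lambda}=\sum_q\tau(q)/h_q=\tau(h^{-1})=\operatorname{Tr}|A|^{-1}.$$
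By (2), this number is $d_X$. Corollary 2.2(a) now gives the limit formula.

If $|A|=\kappa1$, all the indices equal $d_X^2=d^2/\kappa^2$. This is a rational algebraic integer, and it divides $d^2$ because $\kappa^2\in\mathbb Z$. If $\lambda$ is irreducible, then $\mathcal L_1=\mathbb C$, so $A$ is scalar.

*Ergodicity.* Define $T(x)=E_1(RxR^*)$ on $L^2(\mathcal F_1)$. By [CL, Theorem 7.5], $\lambda$ is ergodic exactly when $T$ is the projection onto $\mathbb C1$.

As in Lemma 4.1, $T(x)=E_1\lambda^k(x)$ for all $k\ge1$. So $T$ is a compression of the projection onto the fixed points of $\lambda$. Thus $T\ge0$, and clearly $T(1)=1$. The trace of the operator $T$ is
$$\frac1d\sum_{k,l,i,j}R^{ki}_{kj}\,\overline{R^{li}_{lj}}=\frac1d\operatorname{Tr}(A^*A).$$
So ergodicity is equivalent to $\operatorname{Tr}(A^*A)=d$. By Theorem A, $|A|\ge1$. The condition therefore means $|A|=1$, which is also equivalent to $d\operatorname{Tr}(|A|^{-2})=d^2$. ∎

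## 7. Proof of Theorem C

*Every R-matrix gives a datum.* Apply Theorem E to $\mathcal C_R$. Decompose $X$ into simple objects $Y$, decompose each $FY$ into simple objects, and then decompose their images under $G$. This gives $GFX=\bigoplus_iX_i$ and
$$GF(R)=\bigoplus_{i,j}q_{ij}\,c_{X_i,X_j},$$
where the $q_{ij}$ are values of $\gamma$.

Suppose $X_i$ comes from $Y$, and use the notation of Lemma 5.1. Then $GF(h)$ acts on $X_i$ as $t_i/d_{X_i}$, where
$$t_i=\frac{\kappa\,d_{X_i}}d=\frac{m_p}{d}\cdot\frac{d_{X_i}d_Y}{d_Y^2},\qquad\sum_it_i=\operatorname{tr}h=1.$$
Both $X_i\bar X_i$ and $X_i\,GF(\bar Y)$ are summands of $GF(Y\bar Y)$, which has integer dimension. By Corollary 3.2, $d_{X_i}^2\in\mathbb Z$ and $t_i\in\mathbb Q$.

Every simple $Z\in\mathcal B$ is a summand of a product $W$ of the $X_i$ and their conjugates. Applying Corollary 3.2 to $Z\bar Z\subset W\bar W$ shows that $\mathcal B$ is weakly integral. By (2) and Corollary 2.2(d), $\tau_R$ is the character of this datum.

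For the converse we need a special case of Galindo's construction [Ga, Theorem 1.4]. We include a short proof, which also uses the regular object.

**Lemma 7.1.** Let $T\ne0$ be an object of a unitary braided fusion category in which all dimensions are integers. Let $y\in\operatorname{End}(T^2)$ be a unitary solution of the braid relation. Then there is an R-matrix $R$ with $\tau_R(\beta)=d_T^{-n}\operatorname{tr}\rho_y(\beta)$ for all $\beta\in B_n$.

*Proof.* With $a,b$ running over the simple objects, put $\Omega=\bigoplus_aa^{\oplus d_a}$ and
$$K(Z)=\bigoplus_{a,b}\mathbb C^{d_a}\otimes\operatorname{Hom}(b,aZ)\otimes\mathbb C^{d_b}.$$
This is a \*-functor to Hilbert spaces with $\dim K(Z)=d_\Omega d_Z$. It therefore preserves normalized traces.

Since $\dim\operatorname{Hom}(a',b'\Omega)=d_{a'}d_{b'}$, we can fix unitaries $\operatorname{Hom}(a',b'\Omega)\cong\mathbb C^{d_{b'}}\otimes\mathbb C^{d_{a'}}$. Insert them into the decomposition
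$$\operatorname{Hom}(b,aZ\Omega Z')\cong\bigoplus_{a',b'}\operatorname{Hom}(b',aZ)\otimes\operatorname{Hom}(a',b'\Omega)\otimes\operatorname{Hom}(b,a'Z').$$
We obtain natural unitaries $K(Z\Omega Z')\cong K(Z)\otimes K(Z')$. They are associative because composition is. So with $V=K(T)$ and $T_n=T(\Omega T)^{n-1}$, we have $K(T_n)=V^{\otimes n}$.

Let $w_n:T_n\to T^n\Omega^{n-1}$ move the copies of $\Omega$ to the right using $c_{\Omega,T}$. Put $\hat y=w_2^*(y\otimes1)w_2$. By naturality of $c_{\Omega,-}$, the unitary $w_n$ conjugates the $k$-th copy of $\hat y$ on $T_n$ to $y_k\otimes1$. Hence $R=K(\hat y)$ is an R-matrix, and $\rho_R(\beta)=K(w_n^*(\rho_y(\beta)\otimes1)w_n)$. Now take normalized traces. ∎

*Every datum gives an R-matrix.* Choose positive integers $k_i$ such that the numbers $k_id_{X_i}^2$ are proportional to the $t_i$. In the Deligne power $\mathcal B^{\boxtimes s}$, let $S_i$ be the object with $X_i^{\oplus k_i}$ in the $i$-th factor and $\mathbf 1$ in the others. Then $S_iS_j=S_jS_i$. In $\mathcal B\boxtimes\mathcal B^{\boxtimes s}$ put
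$$T=\bigoplus_iX_i\boxtimes S_i,\qquad\tilde y=\bigoplus_{i,j}q_{ij}\,c_{X_i,X_j}\boxtimes\operatorname{id}_{S_iS_j}.$$
The unitary $\tilde y$ satisfies the braid relation. Since $d_T=\sum_ik_id_{X_i}^2$ is an integer, all dimensions in the subcategory generated by $T$ are integers, by Corollary 3.2.

The diagonal block of $\rho_{\tilde y}(\beta)$ with index $(i_1,\dots,i_n)$ is the corresponding block of $\rho_y(\beta)$, tensored with the identity of $S_{i_1}\cdots S_{i_n}$. Since $d_{S_i}/d_T=t_i/d_{X_i}$, we get $d_T^{-n}\operatorname{tr}\rho_{\tilde y}(\beta)=\chi(\beta)$. Apply Lemma 7.1. ∎

The Property F conjecture [NR] predicts that weakly integral braided fusion categories have finite braid group images. A separate conjecture [RW, GR14] predicts that $\rho_R(B_n)$ is virtually abelian for every R-matrix.

**Corollary 7.2.** The Property F conjecture for unitary categories implies the virtual abelianness conjecture.

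*Proof.* Take a datum for $R$. The representations $\rho_R$ and $\rho_y$ have the same kernel in $B_n$, since their characters agree and come from faithful states. On pure braids, $\rho_y$ is block diagonal, and each block is a scalar multiple of the corresponding block of $\rho_{\oplus X_i}$. So the pure braids in $\ker\rho_{\oplus X_i}$ have abelian image under $\rho_y$. Under Property F they form a subgroup of finite index. ∎

## 8. Proof of Theorem D

A localization is only required to preserve kernels, and $\tau_R$ can differ from the normalized categorical trace. The next proposition recovers the categorical trace from the kernels.

**Proposition 8.1.** Let $X$ and $X'$ be nonzero objects of two UBCs. Suppose $\rho_X$ and $\rho_{X'}$ have the same kernel in $\mathbb CB_n$ for all $n$. Then $\operatorname{tr}\rho_X(\beta)=\operatorname{tr}\rho_{X'}(\beta)$ for all braids $\beta$.

*Proof.* Use the notation of Section 2 with $D_n=\rho_X(\mathbb CB_n)$. By Corollary 2.2(a), the kernels determine $\delta=d_X$. They also determine the normalized trace $\nu_n$ of the left regular representation of $D_n$. Since $g_n\le\delta^{2n}$, the same corollary gives
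$$\nu_n=\frac{\omega(g_n\,\cdot)}{\dim D_n}\le P(n)\,\omega. \tag{8}$$

Let $a\in D_k$ be self-adjoint, and let $n=kl$. Let $\bar a\in D_n$ be the average of the copies of $a$ on $l$ consecutive blocks of $k$ strands. These copies are conjugate by braids, so $\nu_n(a)=\nu_n(\bar a)$.

The copies also commute, and they are independent and identically distributed under $\omega$. Fix $\epsilon>0$. By Hoeffding's inequality, the spectral projection $1_{\{|\bar a-\omega(a)|>\epsilon\}}$ has $\omega$-trace exponentially small in $l$. By (8), its $\nu_n$-trace tends to zero.

Hence $\omega(a)=\lim_l\nu_{kl}(a)$. So the kernels determine $\operatorname{tr}(a)=\delta^k\omega(a)$. ∎

*Proof of Theorem D.* Let $R$ localize the simple object $X$. Let $F:\mathcal C_R\to\mathcal D$ be Müger's functor, and let $X'$ be the image of the generator of $\mathcal C_R$. Write $X'=\bigoplus_iZ_i^{\oplus n_i}$ with pairwise non-isomorphic simple $Z_i$. By Lemma 5.1 and Corollary 3.2, $d_{Z_i}^2\in\mathbb Z$ for all $i$.

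Since $F$ is faithful and braided, $\rho_{X'}$, $\rho_R$ and $\rho_X$ have the same kernels. Every framed oriented link is the blackboard-framed closure of a braid, by Alexander's theorem and stabilization. So Proposition 8.1 shows that $X$ and $X'$ define the same invariant of framed oriented links. In particular $d_X=d_{X'}$.

Put $W=X'\bar X'$ and $T=\mathbf 1\oplus X'\oplus\bar X'$. On a simple summand $Z$ of $W$, the operators
$$L=(\operatorname{id}\otimes\operatorname{tr})(M_{W,T})\qquad\text{and}\qquad\theta_W$$
act by the scalars $s_Z(T)$ and $\theta_Z$. Since $T$ generates the reduced category $\mathcal D$, this pair of scalars equals $(d_T,1)$ exactly when $Z\cong\mathbf 1$. Therefore the projection $\Pi$ onto the $\mathbf 1$-isotypic part of $W$ is a polynomial in $L$ and $\theta_W$. It follows that
$$f=(\operatorname{id}\otimes\operatorname{tr})(\Pi)\in\operatorname{End}(X')$$
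is the value of a linear combination of framed $(1,1)$-tangles coloured by $X'$.

Coloured by the simple object $X$, the same combination evaluates to a scalar $\alpha$. Adjoints of tangle operators are given by reflected tangles. So $\operatorname{tr}((f-\alpha)^*(f-\alpha))$ is a linear combination of framed link invariants. This combination vanishes for $X$, hence also for $X'$. Thus $f=\alpha1$.

Let $p_i\in\operatorname{End}(X')$ be the projection onto one copy of $Z_i$. Then
$$\alpha\,d_{Z_i}=\operatorname{tr}(p_if)=\operatorname{tr}((p_i\otimes1)\Pi)=\dim\operatorname{Hom}(\mathbf 1,Z_i\bar X')=n_i.$$
So $d_X=\sum_in_id_{Z_i}$ is a rational multiple of $d_{Z_1}$, and $d_X^2$ is rational. By Theorem E it is an algebraic integer. Hence $d_X^2\in\mathbb Z$. ∎

## References

- [CD] F. Combes, C. Delaroche, *Groupe modulaire d'une espérance conditionnelle dans une algèbre de von Neumann*, Bull. Soc. Math. France 103 (1975).
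- [CL] R. Conti, G. Lechner, *Yang–Baxter endomorphisms*, arXiv:1909.04127. Numbering follows the September 2019 version.
- [CP] R. Conti, C. Pinzari, *Remarks on the index of endomorphisms of Cuntz algebras*, J. Funct. Anal. 142 (1996).
- [ENO] P. Etingof, D. Nikshych, V. Ostrik, *On fusion categories*, Ann. of Math. 162 (2005).
- [Ga] C. Galindo, *Localization of weakly integral objects in braided fusion categories*, arXiv:2611.27972.
- [GR14] C. Galindo, E. Rowell, *Braid representations from unitary braided vector spaces*, J. Math. Phys. 55 (2014).
- [GR26] C. Galindo, E. Rowell, *Unitary Yang–Baxter operators: towards a classification*, arXiv:2608.16865.
- [Hi] F. Hiai, *Minimizing indices of conditional expectations onto a subfactor*, Publ. RIMS 24 (1988).
- [Jo] V. Jones, *Index for subfactors*, Invent. Math. 72 (1983).
- [Ko] H. Kosaki, *Extension of Jones' theory on index to arbitrary factors*, J. Funct. Anal. 66 (1986).
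- [Le] G. Lechner, *The classification problem for unitary R-matrices with two eigenvalues*, arXiv:2603.20158.
- [LPW] G. Lechner, U. Pennig, S. Wood, *Yang–Baxter representations of the infinite symmetric group*, Adv. Math. 355 (2019).
- [Lo] R. Longo, *Index of subfactors and statistics of quantum fields I, II*, Comm. Math. Phys. 126 (1989) and 130 (1990).
- [LR] R. Longo, J. Roberts, *A theory of dimension*, K-Theory 11 (1997).
- [Mü] M. Müger, *Galois theory for braided tensor categories and the modular closure*, Adv. Math. 150 (2000).
- [NR] D. Naidu, E. Rowell, *A finiteness property for braided fusion categories*, Algebr. Represent. Theory 14 (2011).
- [PP] M. Pimsner, S. Popa, *Entropy and index for subfactors*, Ann. Sci. École Norm. Sup. 19 (1986).
- [RW] E. Rowell, Z. Wang, *Localization of unitary braid group representations*, Comm. Math. Phys. 311 (2012).
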